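\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rmk}[lemma]{Remark}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem*{assum*}{Assumptions}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\din}{\partial_{\mathrm{in}}}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum percolation in three dimensions:\\
vacancies break dynamical localisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study site and bond percolation on the cubic lattice, with independent
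hopping amplitudes of regular distribution on the open edges. We prove that
dynamical localisation fails at zero energy whenever the dilution is positive
and below an absolute constant, however weak or strong the disorder in the
amplitudes. For site percolation on the kagome and pyrochlore lattices we rule
out dynamical localisation with constant amplitudes, in the entire
supercritical phase.
\end{abstract}

\section{Introduction}

This paper deals with the motion of a quantum particle on a percolation
cluster. Let every site of $\Z^3$ be retained with probability $p_s$ and every
bond with probability $p_b$, independently. An edge is \emph{open} if it is
retained together with both of its ends; thus $p_b=1$ is site percolation and
$p_s=1$ is bond percolation. Given amplitudes $h_e\in\mathbb C$, let $H$ be the
self-adjoint operator on $\ell^2(\Z^3)$ with
\begin{equation}\label{eq:H}
H(y,x)=\overline{H(x,y)}=h_e
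\quad\text{if $e=\{x,y\}$ is open and $x_1+x_2+x_3$ is even,}
\end{equation}
and with all other matrix elements equal to zero. We measure the spreading of
the particle by the moments
\begin{equation}\label{eq:M}
M_q(t)=\sup_{x\in\Z^3}\sum_{y\in\Z^3}\|x-y\|^q\,\E|e^{-itH}(y,x)|^2~,
\end{equation}
where $\|\cdot\|$ is the maximum norm. Dynamical localisation means here that
every $M_q$ is bounded in time. This is the case in the subcritical phase,
where the diameter of a cluster has an exponential tail.

The model, with $h_e\equiv1$, goes back to de Gennes, Lafore and Millot
\cite{GLM} and to Kirkpatrick and Eggarter \cite{KE}. Its basic question is
whether the particle is delocalised for some positive dilution. On regular
trees the answer is known: Bordenave \cite{Bor} found absolutely continuous
spectrum at small dilution, and Becker and Oltman \cite{BO} excluded it just
above the percolation threshold. On Euclidean lattices much is known about
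finitely supported eigenfunctions and the density of states
\cite{CCFST,Ves,BSV}, but we are not aware of a proof of delocalisation at any
positive dilution, with constant or with random amplitudes. The recent preprint
\cite{OAI} on extended states in the Anderson model requires a weak, uniformly
distributed potential, whereas vacancies act as an infinite Bernoulli
potential.

Bhola, Biswas, Islam and Damle \cite{BBID} studied the zero modes of
\eqref{eq:H} for generic amplitudes, by means of maximum matchings. On the basis
of their computations they predicted that a particle of zero energy is
localised at every positive site dilution in two dimensions, but has a
delocalised phase on the cubic lattice. Our main result
(Theorem~\ref{thm:main}) establishes such a phase, in the dynamical sense. It is
deduced from a criterion (Theorem~\ref{thm:crit}) which also applies to constant
amplitudes. We add a short argument (Theorem~\ref{thm:line}) which answers the
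dynamical question for constant amplitudes on the kagome and pyrochlore
lattices.

An isolated energy is known to obstruct dynamical localisation in several other
random models. Among them are random polymers \cite{JSS}, Landau Hamiltonians
\cite{GKS}, and trimmed Anderson models \cite{ES}; see also \cite{HKK}, and
\cite{Sha,MSB} for one-dimensional models with sublattice symmetry. Those works
rely on transfer matrices, on a topological index, or on solutions that do not
feel the disorder. Our argument relies on the fluctuations of the number of
vacancies on one sublattice.

\medskip\noindent
The results on the cubic lattice are stated under the following

\begin{assum*}\hfill
\begin{enumerate}
\item[{\bf Inv)}] The amplitudes are independent of one another and of the
percolation, $|h_e|\le1$, and their distributions are invariant under the
translations by $\ell\Z^3$ for some even $\ell$.
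\item[{\bf Reg)}] $\displaystyle\sup_e\,\sup_{z\in\mathbb C}\,
\E\log^+\frac1{|h_e-z|}<\infty$.
\end{enumerate}
\end{assum*}

Every H\"older continuous distribution satisfies {\bf Reg)}. Two examples are
real amplitudes uniform in $[1-\gamma,1]$, and a random magnetic field
$h_e=e^{iA_e}$ with $A_e$ uniform in $[-\gamma,\gamma]$. In both, $\gamma>0$
may be arbitrarily small.

\subsection{Delocalisation on the cubic lattice}

\begin{thm}\label{thm:main}
There is an absolute constant $p_0<1$ with the following property. Suppose that
the Assumptions hold, and that $p_s,p_b\in[p_0,1]$ are not both equal to one.
Then, for every $q\ge9$,
\begin{equation}\label{eq:main}
\limsup_{t\to\infty}\frac{M_q(t)}{(\log t)^{(q-9)/3}}=\infty~.
\end{equation}
The same is true if $e^{-itH}$ is replaced in \eqref{eq:M} with $e^{-itH}g(H)$,
where $g$ is any smooth function equal to one in a neighbourhood of zero.
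\end{thm}

Thus both site and bond percolation pass from dynamical localisation to
dynamical delocalisation as the dilution decreases.

\begin{rmk}
The constant $p_0$ does not depend on the amplitudes, and the undiluted operator
need not have any spectrum near zero. For instance, let $|h_e|\ge1/2$ on a
periodic perfect matching and $|h_e|\le1/20$ elsewhere. For $p_s=p_b=1$ the
interval $(-1/4,1/4)$ is a spectral gap. By Theorem~\ref{thm:main}, an
arbitrarily small dilution creates transport at the centre of this gap.
\end{rmk}

\begin{rmk}
The theorem concerns moments averaged over the disorder. It does not assert that
there is continuous spectrum, nor does it locate the transition. We do not claim
that the exponents are optimal.
\end{rmk}

Theorem~\ref{thm:main} is proved in Section~\ref{s:peierls}.

\subsection{Unscreened vacancies}

Call a site $x$ \emph{unscreened} if
\begin{equation}\label{eq:uns}
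\delta_x\perp\Ker H\qquad\text{and}\qquad\delta_x\notin\Ran H~.
\end{equation}
Informally, a vacancy placed at such a site neither destroys a square summable
zero mode nor creates one on the rest of the lattice. This cannot happen on a
finite graph.

\begin{thm}\label{thm:crit}
Let $p_sp_b<1$, and suppose that either the Assumptions hold or $h_e\equiv1$. If
some site is unscreened with positive probability, then the conclusions of
Theorem~\ref{thm:main} hold.
\end{thm}

The proof is given in Section~\ref{s:crit}; here is an outline. Define the
charge of a state as its mass on the even sites minus its mass on the odd ones.
A vacancy displaces exactly one unit of the charge of the states with energy
$|\lambda|\lesssim e^{-u}$. If the dynamics is localised, the displacement is at
most about $u$. For the exact zero modes, on the other hand, an unscreened
vacancy exchanges its unit of charge with infinity. Hence, in a box of side
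$L\approx u$, the states with $0<|\lambda|\lesssim e^{-u}$ carry a charge that
fluctuates by $L^{3/2}$. But states of non-zero energy are neutral, so only
those near the boundary contribute, and their density is $O(1/u)$. Their charge
is therefore at most about $L^2/u\approx L$, a contradiction. In dimension $d$
one would compare $L^{d/2}$ with $L^{d-2}$, so the argument does not extend to
$d\ge4$.

Under {\bf Reg)} we find unscreened sites by a Peierls argument. We have not
been able to do so for $h_e\equiv1$, and delocalisation on $\Z^3$ remains open
in that case. By Theorem~\ref{thm:crit} and Corollary~\ref{cor:fin}, it would
follow from a purely algebraic statement.

\begin{conjecture}
Let $h_e\equiv1$, and let the dilution be small. With positive probability, no
finitely supported $\phi$ satisfies $H\phi=\delta_0$, and every finitely
supported solution of $H\phi=0$ vanishes at the origin.
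\end{conjecture}

\subsection{Constant amplitudes on line graphs}

The sites of the line graph of a graph $\mathbb G$ are the edges of $\mathbb G$,
two of them being adjacent if they share an end. The kagome and pyrochlore
lattices are the line graphs of the hexagonal and diamond lattices. The next
result is deterministic.

\begin{thm}\label{thm:line}
Let $\mathbb G$ be a simple bipartite graph in which every ball of radius
$r\ge1$ has at most $Cr^d$ vertices. Let $\omega$ be a set of edges of
$\mathbb G$, and let $A$ be the adjacency operator of the line graph restricted
to $\omega$. Suppose that the vertex $o$ lies in an infinite cluster of
$\omega$, and let $\psi$ be the indicator of the edges of $\omega$ at $o$. Then,
for $q>5d-2$ and all sufficiently large $T$,
\[
\frac1T\int_0^\infty e^{-t/T}\sum_{e\in\omega}\dist(e,o)^q\,
|(e^{-itA}\psi)(e)|^2\,dt\ \ge\ c\,T^{\frac{q+2-5d}{2d}}~.
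\]
\end{thm}

For site percolation on the kagome and pyrochlore lattices, the threshold for
dynamical delocalisation thus coincides with the classical one. The proof, which
is much simpler than that of Theorem~\ref{thm:main}, is in
Section~\ref{s:line}.

\section{Preliminaries}

\subsection{Notation}

Set $\sigma(x)=(-1)^{x_1+x_2+x_3}$, and call $x$ even or odd accordingly. We
also write $\sigma$ for the multiplication operator, so that
$\sigma H\sigma=-H$. Note that $\|H\|\le6$. The spectral measure of $H$ at
$\delta_x$ is denoted by $\mu_x$.

Let $B_L=\{x:\|x\|\le L\}$. For $\Lambda\subset\Z^3$, let $\partial\Lambda$ be
the set of lattice edges (open or not) with exactly one end in $\Lambda$, and
let $\din\Lambda$ be the set of these ends.

Let $H^x$ be the operator obtained from $H$ by closing all the edges at $x$. Let
$\xi_x$ be the indicator of the event that either $x$ is not retained, or none
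of its six bonds is. If $p_sp_b<1$, then $\alpha=\E\xi_x$ is positive. Since
$H^x$ is independent of $\xi_x$, and $H=H^x$ when $\xi_x=1$,
\begin{equation}\label{eq:cond}
\E[\xi_xf(H)]=\alpha\,\E f(H^x)~,\quad\text{and}\quad
\E f(H^x)\le\alpha^{-1}\E f(H)\ \text{ for } f\ge0~.
\end{equation}
The variables $\xi_x$ at sites of the same parity are independent.

The letters $C,c$ stand for positive constants, not always the same ones.

\subsection{The resolvent and the sublattice symmetry}

We use the resolvent only at the points $ie^{-u}$, $u\ge0$, normalised as
\[
R_u=(1+ie^uH)^{-1}=\Phi_u-iJ_u~,\qquad
\Phi_u=(1+e^{2u}H^2)^{-1}~,\quad J_u=e^uH\Phi_u~.
\]
The kernel of $\Phi_u=R_u^*R_u$ connects only sites of the same parity, and that
of $J_u$ only sites of opposite parity. Hence $R_u^*=\sigma R_u\sigma$, and
\begin{equation}\label{eq:sym}
\begin{gathered}
R_u(y,y)=\Phi_u(y,y)=\|R_u\delta_y\|^2~,\\
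|J_u(y,z)|\le|R_u(y,z)|=|R_u(z,y)|~.
\end{gathered}
\end{equation}
By the spectral theorem, $\Phi_u$ converges strongly to the projection onto
$\Ker H$ as $u\to\infty$, and
\begin{equation}\label{eq:der}
\frac{d}{du}R_u=(R_u-1)R_u~,\qquad\|R_u-1\|\le1~,\qquad
\frac d{du}\Phi_u=-2J_u^2~.
\end{equation}

Set
\[
m_q(u)=\sup_x\sum_y\|x-y\|^q\,\E|R_u(y,x)|^2~.
\]
We pass from a single energy to the dynamics as Elgart and Sodin do in
\cite[Section~1.2]{ES}: the identity $R_u=\int_0^\infty e^{-s}e^{-ise^uH}ds$
and Jensen's inequality give
\begin{equation}\label{eq:abel}
m_q(u)\le\int_0^\infty e^{-s}M_q(se^u)\,ds~.
\end{equation}

Let $R_u^x=(1+ie^uH^x)^{-1}$ and $v_{x,u}=R_u\delta_x/\|R_u\delta_x\|$. For a
unit vector $v$, write $vv^*$ for the orthogonal projection onto $v$. The next
lemma shows that the effect of a vacancy has the same size at all energy scales.

\begin{lemma}\label{l:vac}
For every $x$ and $u$,
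\[
R_u^x\sigma-R_u\sigma=\sigma(x)\big(\delta_x\delta_x^*-v_{x,u}v_{x,u}^*\big)~.
\]
\end{lemma}

\begin{proof}
The operator $1+ie^uH^x$ is the direct sum of the identity at $x$ and the
restriction of $1+ie^uH$ to $\Z^3\setminus\{x\}$. By the Schur complement
formula,
\[
R_u^x=\delta_x\delta_x^*+R_u-\frac{R_u\delta_x\delta_x^*R_u}{R_u(x,x)}~.
\]
Multiply by $\sigma$ on the right, and use $R_u\sigma=\sigma R_u^*$ and
$R_u(x,x)=\|R_u\delta_x\|^2$.
\end{proof}

\begin{lemma}\label{l:escape}
If $x$ is unscreened, then $v_{x,u}\to0$ weakly as $u\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:uns}, $\mu_x\{0\}=0$ and $\int\lambda^{-2}d\mu_x=\infty$. Therefore
\[
e^{2u}\|R_u\delta_x\|^2=\int\frac{d\mu_x(\lambda)}{e^{-2u}+\lambda^2}
\longrightarrow\infty~.
\]
As $e^u\|HR_u\|\le1$, we get $\|Hv_{x,u}\|\to0$, and so
$\langle\psi,v_{x,u}\rangle\to0$ for $\psi\in\Ran H$. Also,
$v_{x,u}\perp\Ker H$. The claim follows, since $\Ran H+\Ker H$ is dense.
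\end{proof}

\subsection{Coarse-graining of contours}

Let $\mathcal C_n$ be the family of finite sets $\Lambda\ni0$ such that
$\Lambda$ and $\Z^3\setminus\Lambda$ are connected and $|\partial\Lambda|=n$.
Partition $\Z^3$ into dyadic cubes of side $2^k$, which we call $k$-cubes. Let
$\Lambda_k$ be the union of the $k$-cubes more than half of whose sites are in
$\Lambda$; in particular, $\Lambda_0=\Lambda$. The following estimates are due
to Fisher, Fr\"ohlich and Spencer \cite{FFS}. We recall the proof.

\begin{lemma}\label{l:ffs}
There is an absolute constant $C$ such that, for $\Lambda\in\mathcal C_n$,
\begin{enumerate}
\item $\Lambda_k=\varnothing$ if $4^k>Cn$;
\item $|\Lambda_k\triangle\Lambda_{k+1}|\le C2^kn$;
\item $\Lambda_k$ takes at most $\exp(C(k+1)4^{-k}n)$ values as $\Lambda$ ranges
over $\mathcal C_n$.
\end{enumerate}
In particular, $|\mathcal C_n|\le e^{Cn}$.
\end{lemma}

\begin{proof}
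A \emph{face} is a pair of adjacent $k$-cubes, the first inside $\Lambda_k$ and
the second outside. The finite set $\Lambda_k$ is determined by its faces. Both
$\Lambda$ and its complement fill at least a quarter of the box formed by the
two cubes of a face. By the isoperimetric inequality in a box, this box contains
at least $c4^k$ edges of $\partial\Lambda$. Hence there are at most
$j=\lfloor C4^{-k}n\rfloor$ faces, which proves the first item. A $(k+1)$-cube
on which $\Lambda_k$ and $\Lambda_{k+1}$ differ contains a face, and the second
item follows.

For the third item we may assume that $j\ge1$. The set $\din\Lambda$ is
connected by steps of maximum norm one \cite{DP,Tim}. It has at most $n$ sites,
and meets both closed halves of the first coordinate axis. Therefore it is
covered by a walk of at most $3n$ such steps starting at the origin. For every
face, mark a site of $\din\Lambda$ in one of its cubes; given the site, there
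are $12$ possibilities for the face. List the marked sites in the order of the
walk, with repetitions so as to have exactly $j$ entries. The increments of this
list form a vector in $\Z^{3j}$ of $\ell^1$ norm at most $9n$. So the number of
non-empty sets $\Lambda_k$ is at most
\[
12^j\,2^{3j}\binom{9n+3j}{3j}\le\big(C(1+n/j)\big)^{3j}
\le\exp(C(k+1)4^{-k}n)~.\qedhere
\]
\end{proof}

\section{The spectrum near zero}

Here we bound the density of small non-zero energies, and then describe the
kernel of $H$. Throughout the section, either the Assumptions hold or
$h_e\equiv1$.

\subsection{A logarithmic Wegner estimate}

\begin{lemma}\label{l:minor}
Let the Assumptions hold, and fix the percolation configuration. Consider an
$r\times r$ submatrix $D$ of $H$ whose rows have one parity and whose columns
have the other. If the rows can be matched to the columns by open edges, then
$\E\log|\det D|\ge-Cr$, and in particular $\det D\ne0$ almost surely. Otherwise
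$\det D=0$.
\end{lemma}

\begin{proof}
The last claim follows by expanding the determinant. Suppose that there is a
matching, and let $h$ be the entry on one of its edges. Then
$\det D=\pm h\det D'+\beta$, where $D'$ is obtained by deleting the row and the
column of $h$, and $(D',\beta)$ is independent of $h$. By {\bf Reg)},
$\E\log|\det D|\ge\E\log|\det D'|-C$. Now use induction on $r$.
\end{proof}

The next estimate is obtained by the determinant argument of L\"uck \cite{Lu}.

\begin{lemma}\label{l:weg}
Let $\rho(u)=\sup_x\E J_u^2(x,x)$. Then $\int_0^\infty u\rho(u)\,du<\infty$.
\end{lemma}

\begin{proof}
Let $H_L$ be the restriction of $H$ to $B_L$. Its non-zero eigenvalues are
$\pm s_1,\dots,\pm s_r$, where the $s_j$ are the non-zero singular values of the
block with odd rows and even columns. The product $s_1\cdots s_r$ is at least
the modulus of any $r\times r$ minor of this block. If $h_e\equiv1$, one of
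these minors is a non-zero integer. Under the Assumptions, Lemma~\ref{l:minor}
shows that $r$ is almost surely the size of a maximum open matching in $B_L$,
and bounds the corresponding minor. In both cases
$\E\sum_j\log s_j\ge-C|B_L|$. Since $s_j\le6$, it follows that
\[
\E\tr f(H_L)\le C|B_L|
\]
for every continuous $f$ with $f(0)=0$ and $0\le f(\lambda)\le\log^+(1/|\lambda|)$.

Approximating $f$ by polynomials, we see that $\tr f(H_L)$ differs from
$\sum_{x\in B_L}f(H)(x,x)$ by $o(|B_L|)$, uniformly in the disorder. By
periodicity, $\E\int f\,d\mu_x\le C$ for every $x$, with $C$ independent of $f$.
By monotone convergence,
\[
\E\int_{\lambda\ne0}\log^+\frac1{|\lambda|}\,d\mu_x(\lambda)\le C~.
\]
Finally, $J_u^2$ vanishes on $\Ker H$, and for $\lambda\neq0$
\[
\int_0^\infty\frac{u\,e^{2u}\lambda^2}{(1+e^{2u}\lambda^2)^2}\,du
\le\int_0^\infty u\,e^{-2|u+\log|\lambda||}\,du
\le\log^+\frac1{|\lambda|}+\frac12~.
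\]
Integrate against $\E\mu_x$, and sum over $x$ in a period cell.
\end{proof}

\subsection{Zero modes}

The following fact is well known; see Veseli\'c \cite{Ves}.

\begin{lemma}\label{l:ker}
Almost surely, the finitely supported elements of $\Ker H$ are dense in
$\Ker H$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto their orthogonal complement in $\Ker H$.
Suppose that $\psi\in\Ran\Pi$ vanishes at both ends of every edge of
$\partial B_L$. Then $1_{B_L}\psi$ is a finitely supported element of $\Ker H$.
It is thus orthogonal to $\psi$, and so equals zero. Consequently $1_{B_L}\Pi$
has rank at most $CL^2$, whence $\sum_{x\in B_L}\Pi(x,x)\le CL^2$. By
periodicity, $\E\Pi(x,x)=0$ for all $x$.
\end{proof}

\begin{cor}\label{cor:fin}
Let $p_sp_b<1$. Almost surely, if $x$ is not unscreened, then there is a
finitely supported $\phi$ such that either $H\phi=0$ and $\phi(x)\ne0$, or
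$H\phi=\delta_x$.
\end{cor}

\begin{proof}
If $\delta_x$ is not orthogonal to $\Ker H$, apply Lemma~\ref{l:ker}. Otherwise
$\delta_x=H\psi$ for some $\psi\in\ell^2$, which may be taken to live on the
sites of parity opposite to that of $x$. Then $\psi\in\Ker H^x$. By
\eqref{eq:cond}, Lemma~\ref{l:ker} also holds for $H^x$. Hence there is a
finitely supported $\phi\in\Ker H^x$ with $(H\phi)(x)=1$. Its restriction to the
sites of parity opposite to that of $x$ solves $H\phi=\delta_x$.
\end{proof}

\section{Delocalisation}\label{s:crit}

Theorem~\ref{thm:crit} is a consequence of the following statement about the
resolvent.

\begin{prop}\label{p:res}
In the setting of Theorem~\ref{thm:crit}, let $q\ge9$ and $b=(q-9)/3$. Then
$\sup_{u\ge0}(1+u)^{-b}m_q(u)=\infty$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Since $H$ is bounded and of finite range, $M_q$ is bounded on bounded intervals.
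If \eqref{eq:main} fails, then $M_q(t)\le C\log^b(2+t)$ for all $t\ge0$. By
\eqref{eq:abel}, $m_q(u)\le C(1+u)^b$, contrary to Proposition~\ref{p:res}.

Now let $g$ be smooth and equal to one near zero. Each derivative of
$(1-g(\lambda))/(1+ie^u\lambda)$ is bounded on $[-6,6]$, uniformly in $u\ge0$.
By polynomial approximation, the kernel of $R_u(1-g(H))$ decays faster than any
power, uniformly in $u$ and in the disorder. The inequality \eqref{eq:abel} also
holds for $R_ug(H)$ and $e^{-itH}g(H)$, so the same argument applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:res}]
Suppose, to the contrary, that
\begin{equation}\label{eq:hyp}
m_q(u)\le C(1+u)^b~,\qquad u\ge0~.
\end{equation}
By periodicity, there is a coset $\Gamma$ of $\ell\Z^3$ each site of which is
unscreened with the same probability $\theta>0$ (take $\ell=2$ if
$h_e\equiv1$). Replacing $\sigma$ with $-\sigma$ if necessary, we may assume
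that $\sigma=1$ on $\Gamma$. The constants below may depend on the model and on
$q$, but not on the large parameter $L$.

Choose $\chi:\Z^3\to[0,1]$ equal to one on $B_{2L}$ and to zero outside
$B_{3L}$, with $|\chi(y)-\chi(z)|\le\|y-z\|/L$. Set
\[
Q_u(H)=\sum_y\chi(y)\sigma(y)\Phi_u(y,y)~,\qquad
a_x(u)=\langle v_{x,u},\chi v_{x,u}\rangle\in[0,1]~.
\]
By \eqref{eq:sym} and Lemma~\ref{l:vac},
\begin{equation}\label{eq:resp}
Q_u(H^x)-Q_u(H)=1-a_x(u)~,\qquad x\in\Gamma\cap B_L~.
\end{equation}
The limit $Q_\infty=\lim_{u\to\infty}Q_u$ exists, and hence so does
$a_x(\infty)$. By Lemma~\ref{l:escape}, $a_x(\infty)=0$ if $x$ is unscreened.
Therefore
\begin{equation}\label{eq:ainf}
\E a_x(\infty)\le1-\theta~.
\end{equation}

\medskip\noindent
\emph{Step 1: the vector $v_{x,u}$ moves slowly.} Fix $x\in\Gamma\cap B_L$, and
write $v=v_{x,u}$ and $a=a_x(u)$. By \eqref{eq:der},
\[
|a'|=\big|2\operatorname{Re}\langle(\chi-a)v,(R_u-1)v\rangle\big|
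\le2\|(\chi-a)v\|~.
\]
The numbers $|v(y)v(z)|^2$ form a probability distribution on pairs of sites, so
\begin{align*}
\|(\chi-a)v\|^2&=\frac12\sum_{y,z}|\chi(y)-\chi(z)|^2|v(y)v(z)|^2\\
&\le\Big(\sum_{y,z}|\chi(y)-\chi(z)|^q|v(y)v(z)|^2\Big)^{2/q}~.
\end{align*}
Only pairs $y\neq z$ with at least one site in $B_{3L}$ contribute. For these,
Lemma~\ref{l:vac} gives
\[
|v(y)v(z)|\le|R_u(y,z)|+|R_u^x(y,z)|~.
\]
By \eqref{eq:cond}, the expectation of the last sum is thus at most
$CL^{3-q}m_q(u)$. Jensen's inequality and \eqref{eq:hyp} yield
\[
\E|a_x'(u)|\le CL^{-(q-3)/q}(1+u)^{b/q}~.
\]
Further, $\|R_0\delta_x\|^2\ge1/37$, so that $\E(1-a_x(0))\le37L^{-q}m_q(0)$.
Set
\begin{equation}\label{eq:U}
U=c_0L^{(q-3)/(q+b)}~.
\end{equation}
Integrating over $0\le u\le U$ we find that, if $c_0>0$ is small enough, then
for all large $L$
\begin{equation}\label{eq:aU}
\E a_x(U)\ge1-\theta/2~,\qquad x\in\Gamma\cap B_L~.
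\end{equation}

\medskip\noindent
\emph{Step 2: a lower bound on the charge.} Let $Z(H)=Q_\infty(H)-Q_U(H)$. By
\eqref{eq:resp}, \eqref{eq:ainf} and \eqref{eq:aU},
\[
\E\big[Z(H^x)-Z(H)\big]=\E\big[a_x(U)-a_x(\infty)\big]\ge\theta/2~,
\qquad x\in\Gamma\cap B_L~.
\]
Put $W=\sum_{x\in\Gamma\cap B_L}(\xi_x-\alpha)$. Then, by \eqref{eq:cond},
\[
\E[WZ(H)]=\alpha\sum_{x\in\Gamma\cap B_L}\E\big[Z(H^x)-Z(H)\big]\ge cL^3~.
\]
We always have $|WZ(H)|\le CL^6$, and Hoeffding's inequality gives
\[
\Prob\{|W|>L^{3/2}\log L\}\le2\exp(-c\log^2L)~.
\]
It follows that, for large $L$,
\begin{equation}\label{eq:low}
\E|Z(H)|\ge cL^{3/2}/\log L~.
\end{equation}

\medskip\noindent
\emph{Step 3: an upper bound on the charge.} The kernel $|J_u(y,z)|^2$ is
symmetric, and vanishes unless $\sigma(z)=-\sigma(y)$. Hence, by \eqref{eq:der},
\[
\frac{dQ_u}{du}=-2\sum_{y,z}\chi(y)\sigma(y)|J_u(y,z)|^2
=-\sum_{y,z}\sigma(y)\big(\chi(y)-\chi(z)\big)|J_u(y,z)|^2~.
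\]
By H\"older's inequality and \eqref{eq:sym},
\[
\E\Big|\frac{dQ_u}{du}\Big|\le CL^2\sup_y\sum_z\|y-z\|\,\E|J_u(y,z)|^2
\le CL^2\rho(u)^{1-1/q}m_q(u)^{1/q}~.
\]
Integrate over $u\ge U$. Using \eqref{eq:hyp}, H\"older's inequality once more,
and Lemma~\ref{l:weg}, we obtain
\begin{equation}\label{eq:up}
\begin{split}
\E|Z(H)|&\le CL^2\Big(\int_0^\infty u\rho(u)\,du\Big)^{1-1/q}
\Big(\int_U^\infty u^{b+1-q}\,du\Big)^{1/q}\\
&\le CL^2U^{-(q-2-b)/q}\le CL^{2-\gamma}~.
\end{split}
\end{equation}
Here, by \eqref{eq:U} and the choice of $b$,
\[
\gamma=\frac{(q-3)(q-2-b)}{q(q+b)}=\frac{(q-3)(2q+3)}{q(4q-9)}
=\frac12+\frac{3(q-6)}{2q(4q-9)}>\frac12~.
\]
Thus \eqref{eq:low} and \eqref{eq:up} are incompatible for large $L$.
\end{proof}

\section{Absence of screening at small dilution}\label{s:peierls}

\subsection{From zero modes to matchings}

For a finite set $S$ of sites of one parity, let $N(S)$ be the set of sites
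joined to $S$ by an open edge, and let $\df(S)=|S|-|N(S)|$ be the deficiency of
$S$. For sets of the same parity, $N(S\cup S')=N(S)\cup N(S')$ and
$N(S\cap S')\subset N(S)\cap N(S')$, whence
\begin{equation}\label{eq:super}
\df(S\cup S')+\df(S\cap S')\ge\df(S)+\df(S')~.
\end{equation}
Call a site \emph{tight} if it belongs to a finite set $S$ of one parity such
that $\df(S')\le\df(S)$ for all $S'\subset S$. This notion does not involve the
amplitudes. The next lemma is a form of the classical relation between zero
modes and matchings; cf.\ \cite{LH,BBID}.

\begin{lemma}\label{l:hall}
Under the Assumptions, the following holds almost surely. If $\phi$ is finitely
supported and $H\phi$ vanishes outside a single site $y$, then every $x$ with
$\phi(x)\ne0$ is tight.
\end{lemma}

\begin{proof}
Delete the row $y$ of $H$. In the remaining matrix, the column $x$ is a finite
linear combination of other columns of the same parity. Take such a combination
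with as few columns as possible, and let $S$ consist of these columns and of
$x$. Then $S$ is linearly dependent, and its proper subsets $S'$ are not. In
particular, $|N(S')\setminus\{y\}|\ge|S'|$ for all these $S'$. If the same
inequality held for $S$, Hall's theorem would match $S$ into
$N(S)\setminus\{y\}$, and $S$ would be independent by Lemma~\ref{l:minor}. Hence
$|N(S)\setminus\{y\}|<|S|$, and so $\df(S)\ge0\ge\df(S')$.
\end{proof}

\begin{prop}\label{p:tight}
The probability that the origin is tight tends to zero as $p_s,p_b\to1$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{p:tight}, we can choose $p_0<1$ so that every site is tight
with probability at most $1/8$ when $p_s,p_b\ge p_0$. By
Corollary~\ref{cor:fin} and Lemma~\ref{l:hall}, the origin is almost surely
unscreened unless it or one of its six neighbours is tight. So it is unscreened
with probability at least $1/8$, and Theorem~\ref{thm:crit} applies.
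\end{proof}

\subsection{Shifting the disorder}

To prove Proposition~\ref{p:tight} we use the method that Ding and Zhuang
\cite{DZ} devised for the random field Ising model, in which the Peierls
transformation acts on the disorder. Our transformation is the shift by one
lattice unit, as in Dobrushin's treatment of the hard-core gas \cite{Dob}.

Let $\omega_x$ record which of the site $x$ and the three bonds $\{x,x+e_j\}$
are retained. These variables are independent and identically distributed, and
the state of an edge is determined by their values at its two ends. Call $x$
\emph{defective} unless all four objects are retained. This has probability
$\varepsilon=1-p_sp_b^3$. Fix $L$, and set
\[
F(\omega)=\max\{\df(S):\ S\text{ is a set of even sites of }B_L\}~.
\]
Changing one variable $\omega_x$ affects only the edges at $x$, and so changes
$F$ by at most $6$. Let $S_L$ be a maximiser of the largest cardinality (it is
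unique, by \eqref{eq:super}).

A finite set $\Lambda$ splits into maximal segments in the direction $e_1$. Let
$\omega^\Lambda$ be obtained from $\omega$ by a cyclic shift in each of these
segments. Thus $\omega^\Lambda_{x+e_1}=\omega_x$ if $x,x+e_1\in\Lambda$, the
value at the right end of a segment moves to its left end, and
$\omega^\Lambda=\omega$ outside $\Lambda$. Put
\[
X_\Lambda=F(\omega^\Lambda)-F(\omega)~,
\]
and let $\nu(\Lambda)$ be the number of sites of $\din\Lambda$ that are incident
to a closed edge of $\omega$.

\begin{lemma}\label{l:gain}
If $0\in S_L$, then $X_\Lambda\ge n/6-\nu(\Lambda)$ for some $n$ and some
$\Lambda\in\mathcal C_n$.
\end{lemma}

\begin{proof}
Add to $S_L$ all the lattice neighbours of its sites, and let $V$ be the
connected component of the origin in the resulting subset of $\Z^3$. Let
$\Lambda$ be the complement of the infinite component of $\Z^3\setminus V$. Then
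$\Lambda\subset B_{L+1}$, and $\Lambda\in\mathcal C_n$ with
$n=|\partial\Lambda|$.

Consider an edge of $\partial\Lambda$. Its inner end is in $V$, and its outer
end is neither in $S_L$ nor adjacent to $S_L$. Therefore the inner end is odd,
and is a lattice neighbour of $S_{\rm in}=S_L\cap\Lambda$. This has two
consequences. First, the sites of $S_{\rm out}=S_L\setminus\Lambda$ have no
neighbours in $\Lambda$, so that
\[
F(\omega)=\df(S_{\rm in})+\df(S_{\rm out})~.
\]
Second, every even site of $\Lambda$ has all its six neighbours in $\Lambda$. In
particular it lies in $B_L$, and a count of edges gives
$|\Lambda_{\rm odd}|-|\Lambda_{\rm even}|=n/6$.

Let $Y=\Lambda_{\rm odd}\setminus(N(S_{\rm in})\cup\din\Lambda)$. A site of
$\din\Lambda$ all of whose edges are open belongs to $N(S_{\rm in})$, so
$|Y|\ge|\Lambda_{\rm odd}|-|N(S_{\rm in})|-\nu(\Lambda)$. Also,
$N(Y)\subset\Lambda_{\rm even}\setminus S_{\rm in}$. Hence
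\[
\df(Y)\ge\df(S_{\rm in})+n/6-\nu(\Lambda)~.
\]
If $x$ is in $Y$ or is a lattice neighbour of $Y$, then both $x$ and $x+e_1$ are
in $\Lambda$. Thus $Y+e_1$ is a set of even sites of $\Lambda$, and its
deficiency in $\omega^\Lambda$ equals that of $Y$ in $\omega$. The deficiency of
$S_{\rm out}$ is the same in the two configurations. Applying \eqref{eq:super}
in $\omega^\Lambda$ to the disjoint sets $Y+e_1$ and $S_{\rm out}$, we get
\[
F(\omega^\Lambda)\ge\df(Y)+\df(S_{\rm out})\ge F(\omega)+n/6-\nu(\Lambda)~.
\qedhere
\]
\end{proof}

\begin{lemma}\label{l:conc}
For every $\kappa>0$ there is $\varepsilon_0>0$, independent of $L$, such that
for $\varepsilon\le\varepsilon_0$, all finite $\Lambda\ne\Lambda'$, and all
$s>0$,
\[
\Prob\{X_\Lambda-X_{\Lambda'}\ge s\}\le
\exp\Big(-\frac{s^2}{12\kappa|\Lambda\triangle\Lambda'|}\Big)~.
\]
\end{lemma}

\begin{proof}
The configurations $\omega^\Lambda$ and $\omega^{\Lambda'}$ read the same
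coordinate of $\omega$ at the site $x$, except in two cases. In the first, $x$
or $x-e_1$ is in $\Lambda\triangle\Lambda'$. In the second, $x$ is the left end
of a segment of $\Lambda$ and of a segment of $\Lambda'$, of different lengths;
then the site following the shorter segment is in $\Lambda\triangle\Lambda'$,
and it determines $x$. Hence $\omega^{\Lambda'}$ is obtained from
$\omega^\Lambda$ by permuting the coordinates in a deterministic set $I$ with
$|I|\le3|\Lambda\triangle\Lambda'|$.

The coordinates of $\omega^\Lambda$ are independent and identically distributed.
Given those outside $I$, the difference
$X_\Lambda-X_{\Lambda'}=F(\omega^\Lambda)-F(\omega^{\Lambda'})$ therefore has
mean zero. It changes by at most $12$ when one coordinate is changed. Reveal the
coordinates in $I$ one by one. Each of the resulting martingale differences
$\Delta$ satisfies $|\Delta|\le12$. Its conditional variance is at most
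$144\varepsilon$, since the revealed coordinate takes one particular value with
probability $1-\varepsilon$. The conditional expectation of $e^{\tau\Delta}$,
$\tau>0$, is thus at most
\[
\min\big(e^{12\tau},\ 1+72\,\varepsilon\tau^2e^{12\tau}\big)~.
\]
This is bounded by $e^{\kappa\tau^2}$ if $72\,\varepsilon e^{144/\kappa}\le\kappa$:
use the first term for $\tau\ge12/\kappa$, and the second one otherwise. The
exponential Chebyshev inequality now bounds the probability by
$\exp(-s^2/(4\kappa|I|))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tight}]
Suppose that the origin is tight, and let $S$ be as in the definition. If
$S\subset B_L$, then \eqref{eq:super} and the inequality
$\df(S\cap S_L)\le\df(S)$ show that $S\cup S_L$ is a maximiser, whence
$S\subset S_L$. So $0\in S_L$ for all large $L$. By Fatou's lemma and
Lemma~\ref{l:gain}, it suffices to show that the sums
\begin{align*}
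\Sigma_1&=\sum_n\Prob\{\nu(\Lambda)\ge n/12\text{ for some }\Lambda\in\mathcal C_n\}~,\\
\Sigma_2&=\sum_n\Prob\{X_\Lambda\ge n/12\text{ for some }\Lambda\in\mathcal C_n\}
\end{align*}
tend to zero with $\varepsilon$, uniformly in $L$.

Every closed edge has a defective end. If $\nu(\Lambda)\ge n/12$, then there are
at least $n/84$ defective sites among the at most $7n$ sites in or adjacent to
$\din\Lambda$. By Lemma~\ref{l:ffs},
\[
\Sigma_1\le\sum_{n\ge1}e^{Cn}2^{7n}\varepsilon^{n/84}\longrightarrow0~.
\]

For $\Lambda\in\mathcal C_n$ we have
$X_\Lambda=\sum_k(X_{\Lambda_k}-X_{\Lambda_{k+1}})$, where the sum is over
$k\ge0$ with $4^k\le Cn$. If $X_\Lambda\ge n/12$, then for one of these $k$
\[
X_{\Lambda_k}-X_{\Lambda_{k+1}}\ge\frac{n}{24(k+1)^2}~.
\]
Take a union bound over the pairs $(\Lambda_k,\Lambda_{k+1})$. By
Lemmas~\ref{l:ffs} and \ref{l:conc}, for $\varepsilon\le\varepsilon_0(\kappa)$,
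\[
\Sigma_2\le\sum_{n\ge1}\ \sum_{k:\,4^k\le Cn}
\exp\Big(\frac{C(k+1)n}{4^k}-\frac{cn}{\kappa\,2^k(k+1)^4}\Big)~.
\]
Since $(k+1)^52^{-k}$ is bounded, for small $\kappa$ the first term in the
exponent is at most half of the second. Moreover,
$n2^{-k}(k+1)^{-4}\ge cn^{1/3}$ when $4^k\le Cn$. Therefore
\[
\Sigma_2\le C\sum_{n\ge1}\log(1+n)\exp(-cn^{1/3}/\kappa)~,
\]
and this is as small as we wish if $\kappa$ is small.
\end{proof}

\section{Line graphs}\label{s:line}

The proof below uses the factorisation of the adjacency operator of a line
graph, familiar from the theory of flat bands \cite{Mie,CPS}. It identifies the
energy $-2$ with the bottom of the spectrum of a graph Laplacian. Transport
generated by the bottom of the spectrum of a one-dimensional divergence-form
operator is studied in \cite{LWZ}.

\begin{proof}[Proof of Theorem~\ref{thm:line}]
For $e\in\omega$, let $e_+$ and $e_-$ be its ends in the two parts of
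$\mathbb G$, and set $(\nabla w)(e)=w(e_+)-w(e_-)$. Then $A+2=\nabla\nabla^*$ and
$\nabla\delta_o=\pm\psi$. Let $w\in\ell^2(\mathbb G)$ solve
\begin{equation}\label{eq:w}
w+iT\nabla^*\nabla w=\delta_o~.
\end{equation}
Then
\[
\pm\nabla w=(1+iT(A+2))^{-1}\psi
=\frac1T\int_0^\infty e^{-t/T}e^{-it(A+2)}\psi\,dt~.
\]
By Jensen's inequality, it suffices to bound
$\sum_e\dist(e,o)^q|\nabla w(e)|^2$ from below.

The scalar product of \eqref{eq:w} with $w$ shows that $\|w\|^2$ and
$T\|\nabla w\|^2$ are both at most $|w(o)|$. Summing the increments of $|w|^2$
along an infinite self-avoiding path in $\omega$ that starts at $o$, we get
\[
|w(o)|^2\le2\|w\|\,\|\nabla w\|\le2T^{-1/2}|w(o)|~.
\]
Hence $\|w\|^2\le2T^{-1/2}$. Let $r=c_0T^{1/(2d)}$ with a small $c_0>0$. For
every integer $k\le r$, the Cauchy--Schwarz inequality bounds the sum of $|w|$
over the ball of radius $k$ about $o$ by $1/2$. Summing \eqref{eq:w} over this
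ball, we obtain
\[
\sum_{e\in E_k}|\nabla w(e)|\ge\frac1{2T}~,
\]
where $E_k$ is the set of edges of $\omega$ that leave the ball. The sets $E_k$
with $r/2\le k\le r$ are disjoint, and contain at most $Cr^d$ edges in total. By
the Cauchy--Schwarz inequality, for large $T$,
\[
\sum_e\dist(e,o)^q|\nabla w(e)|^2\ge c\,r^{q}\,\frac{(r/T)^2}{r^d}
\ge c\,T^{\frac{q+2-5d}{2d}}~.\qedhere
\]
\end{proof}

\end{document}
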